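\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{quest}{Question}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\e}{\varepsilon}
\newcommand{\II}{\mathrm{II}}

\title{Locally symmetric metrics need not realize the minimal volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On every compact quotient of $(\HH)^n$, $n\geqslant2$, the locally symmetric
metric can be deformed into metrics with $|K|\leqslant1$ and smaller volume.
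The same holds for every compact locally symmetric space of noncompact type and
higher rank with a local factor $\HH$, and for products with a complex
hyperbolic manifold of positive first Betti number. This answers in the
negative a question of Connell and Farb on Gromov's minimal volume.
\end{abstract}

\section{Introduction}

All manifolds are connected, and compact manifolds have no boundary. The
minimal volume of a compact manifold $M$, introduced by Gromov \cite{Gro82}, is
\[\MinVol(M)=\inf\{\Vol(M,g)\ :\ |K(g)|\leqslant 1\},\]
where $K(g)$ is the sectional curvature.

Suppose that $M$ is locally symmetric of noncompact type. We scale each
irreducible factor of the universal cover so that its least sectional curvature
is $-1$, and call the resulting metric $g_0$. By Mostow rigidity and the
Gauss--Bonnet formula, no locally symmetric metric on $M$ with $|K|\leqslant1$
has smaller volume than $g_0$. The subject of this paper is the following
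question of Connell and Farb (\cite{CF03b}, section 1.6).

\begin{quest}\label{question}
Is it true that $\MinVol(M)=\Vol(M,g_0)$ for every compact locally symmetric
space $M$ of noncompact type?
\end{quest}

For real hyperbolic manifolds this was conjectured by Gromov and proved by
Besson, Courtois and Gallot \cite{BCG95}, as a consequence of their theorem on
minimal entropy. To our knowledge, no other case had been decided. We show that
the answer is no.

In what follows, a \emph{complex hyperbolic manifold} $(N,g_N)$ is a compact
K\"ahler manifold of complex dimension $m\geqslant1$ and holomorphic sectional
curvature $-1$. For $m=1$ it is an oriented hyperbolic surface.

\begin{thm}[Main theorem]\label{main}
Let $(M,g_0)$ be a compact locally symmetric space of noncompact type. Assume
that one of the following holds:
\begin{enumerate}
\item[(a)] $\dim M>2$ and the universal cover of $M$ has a factor $\HH$;
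\item[(b)] $M$ is a Riemannian product $N\times Y$, where $N$ is complex
hyperbolic, $b_1(N)>0$ and $\dim Y>0$.
\end{enumerate}
Then there is a smooth path of metrics $g_\e$ starting at $g_0$ such that, for
all small $\e>0$,
\[|K(g_\e)|\leqslant1\quad\text{and}\quad\Vol(M,g_\e)<\Vol(M,g_0).\]
In particular $\MinVol(M)<\Vol(M,g_0)$.
\end{thm}

So $g_0$ is not even a local minimum. Case (a) contains the quotients of
$(\HH)^n$, $n\geqslant2$, by all torsion-free uniform lattices of
$(\PSL_2(\R))^n$. This includes the irreducible lattices, for which $g_0$ has
no locally symmetric deformation apart from rescalings. Case (b) shows that
two-dimensional factors are not needed, since complex hyperbolic manifolds with
$b_1>0$ exist in every dimension \cite{Kaz77}. For such a manifold $N$ with
$m\geqslant2$, the metric $g_0$ on $N\times N$ is, up to homothety, the only
minimizer of the normalized volume entropy \cite{CF03a}, but it does not
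realize the minimal volume.

Earlier work on Question \ref{question} consists of lower bounds. The minimal
volume of $M$ is positive, because its simplicial volume is (\cite{Gro82},
\cite{LS06}; see \cite{BK08} for the exact simplicial volume of quotients of
$\HH\times\HH$). For quotients of $(\HH)^n$, Merlin \cite{Mer16} derives the
estimate
\begin{equation}\label{merlin}
\MinVol(M)\geqslant\Bigl(\frac{\sqrt n}{2n-1}\Bigr)^{2n}\Vol(M,g_0)
\end{equation}
from an entropy inequality. On complex hyperbolic surfaces, LeBrun \cite{LeB01}
proved that a multiple of $g_0$ minimizes volume under a lower bound on a
combination of the sectional and scalar curvatures. Song \cite{Son21} studied
the existence of minimizers for a variant of the minimal volume.

Our construction also gives a uniform statement in which the second factor is
arbitrary.

\begin{thm}\label{product}
Let $N$ be a complex hyperbolic manifold with $b_1(N)>0$ and let
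$k\geqslant1$. There is a constant $\Theta=\Theta(N,k)<1$ such that every
compact $k$-manifold $Y$ satisfies
\[\MinVol(N\times Y)\leqslant\Theta\,\Vol(N,g_N)\,\MinVol(Y).\]
\end{thm}

Here is the idea, for a product $\Sigma\times Y$ with $\Sigma$ a hyperbolic
surface. The constraint $|K|\leqslant1$ is saturated only on planes tangent to
one of the factors. Let the hyperbolic structure of $\Sigma\times\{y\}$ vary
with $y$. These slices become minimal surfaces which are not totally geodesic.
By the Gauss equation the ambient curvature of their tangent planes rises
above $-1$, which leaves room to shrink them. In general this gain is lost on
nearby planes, because of the Codazzi components of the curvature tensor. These
components vanish to first order if the variation is given by holomorphic
quadratic differentials.

The relation between quadratic differentials, variations of hyperbolic metrics
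and minimal surfaces is classical (\cite{Uhl83}, \cite{Wol89}, \cite{KS07}),
and the oscillating perturbation of section \ref{complex} is modelled on Nash's
twist \cite{Nas54}. What is new is their use to decrease volume under a
curvature bound.

Section \ref{method} gives a criterion for a metric close to a product to
satisfy $|K|\leqslant1$. Case (a) is proved in section \ref{plane}; case (b)
and Theorem \ref{product} are proved in section \ref{complex}. In section
\ref{applications} we deduce that, on a product of $n$ surfaces, $g_0$ misses
the minimal volume by a factor exponential in $n$.

We do not compute $\MinVol(M)$, and Question \ref{question} remains open when
the universal cover is irreducible and not real hyperbolic. We do not settle
the minimal entropy problem in higher rank either. Concerning that problem, we
show at the end of the paper that the form used in \cite{Mer16} is not a
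calibration, so that the proof of \eqref{merlin} given there needs an
additional argument. None of our results depends on \cite{Mer16}.

\section{Deformation method}\label{method}

\subsection{A criterion for the curvature bound}

Let $V=V_0\oplus\dots\oplus V_r$ be an orthogonal decomposition of a Euclidean
space and let $R$ be an algebraic curvature tensor on $V$. We view $R$ as a
symmetric bilinear form on $\Lambda^2V$, so that $K(P)=R(\xi_P,\xi_P)$ when
$\xi_P$ is a unit bivector of the plane $P$. For $\xi\in\Lambda^2V$, let $\xi_i$
be its component in $\Lambda^2V_i$, and put
\[R^\circ(\xi,\xi')=\sum_iR(\xi_i,\xi'_i).\]
For a plane $P\subset V_i$, let $c(P)$ be the norm of the linear form
$R(\xi_P,\cdot)$ restricted to $V_i\wedge V_i^\perp$.

\begin{lem}\label{criterion}
Assume that $R-R^\circ$ has operator norm at most $1/6$, and that
\[|K(P)|+4c(P)^2\leqslant1\]
for every plane $P$ contained in one of the $V_i$. Then $|K|\leqslant1$ on all
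planes of $V$.
\end{lem}

\begin{proof}
Let $\xi$ be a unit decomposable bivector and let $\zeta=\xi-\sum\xi_i$. For
each $i$, write $\xi=\xi_i+\zeta_i+\xi_i^\perp$ with
$\zeta_i\in V_i\wedge V_i^\perp$ and $\xi_i^\perp\in\Lambda^2V_i^\perp$. Then
$\sum|\zeta_i|^2=2|\zeta|^2$.

Fix $i$, and choose an orthonormal basis of the plane of $\xi$ which
diagonalizes the squared norm of the projection to $V_i$. This gives
$\xi=(x+y)\wedge(x'+y')$, where $x,x'\in V_i$ are orthogonal and
$y,y'\in V_i^\perp$ are orthogonal. Hence $\xi_i=x\wedge x'$ is decomposable and
\begin{equation}\label{plucker}
2|\xi_i||\xi_i^\perp|=2|x||x'||y||y'|
\leqslant|x|^2|y'|^2+|x'|^2|y|^2=|\zeta_i|^2.
\end{equation}

Put $w_i=2(\zeta-\zeta_i)+\sum_{j\neq i}\xi_j$. It lies in $\Lambda^2V_i^\perp$
and $|w_i|\leqslant2|\xi_i^\perp|$. We have
\[R(\xi,\xi)=\sum_i\bigl(R(\xi_i,\xi_i)+2R(\xi_i,\zeta_i)\bigr)
+\Bigl[R(\zeta,\zeta)+\sum_iR(\xi_i,w_i)\Bigr].\]
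In the square bracket one may replace $R$ by $R-R^\circ$. By \eqref{plucker},
its absolute value is at most
$\frac16(|\zeta|^2+\sum|\zeta_i|^2)=\frac12|\zeta|^2$. If $\xi_i\neq0$ and $P_i$
is its plane, then
\[|R(\xi_i,\xi_i)+2R(\xi_i,\zeta_i)|
\leqslant\bigl(|K(P_i)|+4c(P_i)^2\bigr)|\xi_i|^2+\tfrac14|\zeta_i|^2
\leqslant|\xi_i|^2+\tfrac14|\zeta_i|^2.\]
Adding these estimates gives
$|R(\xi,\xi)|\leqslant\sum|\xi_i|^2+|\zeta|^2=1$.
\end{proof}

\subsection{Metrics for which the factors stay orthogonal}\label{blocks}

Let $g_0$ be a product metric on $U_0\times\dots\times U_r$. We consider
metrics $g_\e=g_0+O(\e)$ for which the factors remain orthogonal, but where the
metric on each factor may depend on all the variables. A \emph{leaf} is a copy
of some $U_i$, obtained by fixing the other variables.

Let $\nu$ be a tangent vector to the product of the other factors, seen as a
normal field along the leaf. By the Koszul formula, the second fundamental form
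of the leaf in the direction $\nu$ is
\begin{equation}\label{koszul}
\II_\nu=-\tfrac12\,\partial_\nu\bigl(g_\e|_{TU_i}\bigr).
\end{equation}
Suppose that $\II_\nu=\e B_\nu+O(\e^2)$ in the $\mathcal C^1$ topology along
the leaf. Let $P$ be a plane tangent to the leaf, with $g_0$-orthonormal basis
$(v,v')$. The Gauss and Codazzi equations give, for the metric $g_\e$,
\begin{align}
K(P)&=K^{\mathrm{leaf}}(P)-\e^2\sum_\nu\det(B_\nu|_P)+O(\e^3),\label{gauss}\\
c(P)&\leqslant\e\sum_\nu|d^\nabla B_\nu(v,v')|+O(\e^2).\label{codazzi}
\end{align}
Here $K^{\mathrm{leaf}}$ is the curvature of the metric induced by $g_\e$, the
vector $\nu$ runs over a $g_0$-orthonormal normal basis, and
\[d^\nabla B(v,v')=(\nabla_vB)(v',\cdot)-(\nabla_{v'}B)(v,\cdot).\]
Determinants, norms and covariant derivatives on the right are those of $g_0$.
This is allowed because the tangent and normal connections of $g_\e$ along the
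leaf differ from those of $g_0$ by $O(\e)$, while $\II$ is itself $O(\e)$.

If the metric on $U_i$ is left unchanged, its leaves are totally geodesic by
\eqref{koszul}. Planes tangent to them keep their curvature and have $c(P)=0$.

\section{The case of a factor $\HH$}\label{plane}

In this section $M=\Gamma\backslash X$ is as in case (a). Write
$X=Y\times(\HH)^r$, where $r\geqslant1$ and $Y$ has no factor $\HH$ (it may be a
point). Let $TX=V_0\oplus V_1\oplus\dots\oplus V_r$ be the corresponding
splitting, with $V_0=TY$. The group $\Gamma$ preserves $V_0$ and permutes
$V_1,\dots,V_r$. We identify symmetric endomorphisms with symmetric bilinear
forms by means of $g_0$.

\subsection{Quadratic differentials along the leaves}

A symmetric tensor $A$ is called \emph{Codazzi} if $d^\nabla A=0$. On a
surface, the traceless Codazzi tensors are locally the real parts of
holomorphic quadratic differentials.

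\begin{lem}\label{series}
There is a smooth $\Gamma$-invariant field of symmetric endomorphisms
$A=0\oplus A_1\oplus\dots\oplus A_r$ of $TX$ such that
\begin{enumerate}
\item each $A_i$ is traceless, and Codazzi on each leaf tangent to $V_i$;
\item $\partial_\nu A_1\neq0$ for some vector $\nu$ orthogonal to $V_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $X=\HH\times Z$, where $\HH$ is tangent to $V_1$; then $\dim Z>0$. Let
$\Gamma_1$ be the stabilizer of $V_1$ in $\Gamma$, and let $\Gamma_0$ be the
kernel of the action of $\Gamma_1$ on $Z$. It acts freely and properly on
$\HH$. Up to finite index, $\Gamma$ is a product of irreducible lattices
(\cite{Rag72}, chapter V), so $\Gamma_0$ is either trivial or cocompact.

In both cases there is a nonzero $\Gamma_0$-invariant traceless Codazzi tensor
$A^0$ on $\HH$ whose norm is integrable on $\Gamma_0\backslash\HH$. In the first
case take $\re(dz^2)$ in the disk model. In the second case, such tensors form
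a space of dimension $-3\chi(\Gamma_0\backslash\HH)>0$.

For a smooth compactly supported function $\psi$ on $Z$, consider the
Poincar\'e series
\[A=\sum_{\gamma\in\Gamma_0\backslash\Gamma}\gamma^*(\psi A^0).\]
Let $\Phi(x,z)=|A^0(x)|$ if $z$ is within distance $1$ of the support of $\psi$,
and $\Phi(x,z)=0$ otherwise. It is integrable on $\Gamma_0\backslash X$. By the
Cauchy estimates, the derivatives of order $j$ of $\psi A^0$ on a ball $B(p,1)$
are at most $C_j\int_{B(p,3)}\Phi$, with $C_j$ independent of $p$. Since
$\Gamma$ is discrete,
\[\sum_{\gamma\in\Gamma_0\backslash\Gamma}\int_{B(\gamma p,3)}\Phi
\leqslant C\int_{\Gamma_0\backslash X}\Phi<\infty.\]
So the series converges absolutely and locally uniformly, with all its
derivatives. Its sum is $\Gamma$-invariant and satisfies the first property.

The block $A_1$ is the sum over $\Gamma_0\backslash\Gamma_1$. As $\Gamma_1$ is
countable, we can choose $z_0\in Z$ fixed by no element of
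$\Gamma_1\setminus\Gamma_0$, and $z_1\in Z$ outside the orbit of $z_0$. Take
$0\leqslant\psi\leqslant1$ with $\psi(z_0)=1$, and let its support shrink to
$z_0$. By dominated convergence, $A_1(x,z_0)\to A^0(x)$ and $A_1(x,z_1)\to0$ for
each $x$. Hence $A_1$ depends on $z$ when the support is small enough.
\end{proof}

\subsection{Definition of the metric}

For $1\leqslant i\leqslant r$, put
\[a_i=-\det A_i,\qquad b_i=-\sum_\nu\det(\partial_\nu A_i),\]
where $\nu$ runs over an orthonormal basis of $V_i^\perp$. A nonzero traceless
symmetric endomorphism of a plane has negative determinant. So $b=\sum b_i$ is
a nonnegative function on $M$, and it is not identically zero. Fix $\delta>0$
such that
\begin{equation}\label{delta}
r\delta\Vol(M,g_0)<\int_Mb\,dv_{g_0}.
\end{equation}

Let $\Delta_i$ be the Laplacian (the trace of the Hessian) along the leaves
tangent to $V_i$. On $\HH$, the operator $(2-\Delta)^{-1}$ is the convolution
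with a positive radial kernel of total mass $1/2$. Applying it on each leaf, we
get a bounded solution $u_i$ of
\begin{equation}\label{resolvent}
2u_i-\Delta_iu_i=a_i-b_i+\delta.
\end{equation}
All derivatives of the right-hand side are bounded, and transverse derivatives
commute with the convolution. Together with elliptic estimates in the leaves,
this shows that $u_i$ is smooth. The construction commutes with isometries, so
$\Gamma$ permutes the $u_i$ in the same way as the $V_i$.

We define $g_\e$ by declaring the $V_i$ orthogonal, with $g_\e=g_0$ on $V_0$ and
\[g_\e(v,v')=e^{2\e^2u_i}\,g_0\bigl((1+\e A_i)v,(1+\e A_i)v'\bigr)
\quad\text{for }v,v'\in V_i,\ i\geqslant1.\]
For small $\e$ this is a $\Gamma$-invariant metric, hence a metric on $M$. The
error terms below are uniform because $M$ is compact.

\subsection{Curvature and volume of $g_\e$}

Consider a leaf tangent to $V_i$, $i\geqslant1$. The tensor $T=1+\e A_i$ is
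Codazzi, so $T^{-1}\circ\nabla\circ T$ is torsion-free. It is therefore the
Levi-Civita connection of $g_0(T\cdot,T\cdot)$, and this metric has curvature
$-1/\det T=-1/(1-\e^2a_i)$. After the conformal change we get
\[K^{\mathrm{leaf}}=-1+\e^2(2u_i-\Delta_iu_i-a_i)+O(\e^3).\]
By \eqref{koszul}, we are in the situation of paragraph \ref{blocks} with
$B_\nu=-\partial_\nu A_i$. Differentiating the equation $d^\nabla A_i=0$ in the
direction $\nu$ gives $d^\nabla B_\nu=0$. So \eqref{gauss}, \eqref{codazzi} and
\eqref{resolvent} give
\[K(V_i)=-1+\delta\e^2+O(\e^3),\qquad c(V_i)=O(\e^2).\]
Thus $|K(V_i)|+4c(V_i)^2<1$ for small $\e>0$. Planes in $V_0$ have
$|K|\leqslant1$ and $c=0$. Finally $R-R^\circ=O(\e)$, since it vanishes for
$g_0$. Lemma \ref{criterion} gives $|K(g_\e)|\leqslant1$.

The density of $dv_{g_\e}$ with respect to $dv_{g_0}$ is
\[\prod_{i=1}^re^{2\e^2u_i}(1-\e^2a_i)
=1+\e^2\sum_{i=1}^r(\Delta_iu_i-b_i+\delta)+O(\e^4).\]
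The function $\sum\Delta_iu_i$ is the divergence of a vector field on $M$,
namely the sum of the gradients of the $u_i$ along their leaves. Therefore
\[\Vol(M,g_\e)=\Vol(M,g_0)-\e^2\int_M(b-r\delta)\,dv_{g_0}+O(\e^4).\]
By \eqref{delta}, case (a) of the main theorem follows.

\section{The case of a complex hyperbolic factor}\label{complex}

When $m\geqslant2$, the curvature of $N$ equals $-1$ on a whole family of planes
at each point, namely the complex lines. The analogue of \eqref{resolvent} is
then overdetermined. We replace it by an inequality, which can be solved
explicitly with a holomorphic $1$-form. The result is as follows.

\begin{prop}\label{uniform}
Let $N$ be complex hyperbolic with $b_1(N)>0$, let $k\geqslant1$ and
$0<d\leqslant1$. There are constants $\e_0,\sigma>0$, depending only on
$(N,k,d)$, with the following property. For every compact Riemannian
$k$-manifold $(Y,g_Y)$ with $|K|\leqslant1$ and diameter at least $d$, there is
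a smooth path of metrics $g_\e$ on $N\times Y$, starting at $g_N\oplus g_Y$, such
that for $0\leqslant\e\leqslant\e_0$,
\[|K(g_\e)|\leqslant1\quad\text{and}\quad
\Vol(g_\e)\leqslant(1-\sigma\e^2)\Vol(g_N)\Vol(g_Y).\]
\end{prop}

\subsection{Tensors attached to a holomorphic form}

For a plane $P\subset TN$ with orthonormal basis $(v,v')$, put
$\tau(P)=(1-g_N(Jv,v')^2)^{1/2}$. Then
\[K_{g_N}(P)=-1+\tfrac34\tau(P)^2,\]
and $P$ is at distance $O(\tau(P))$ from the complex line spanned by $v$ and
$Jv$. For a symmetric tensor $T$ on $N$, let $K'_T(P)$ be the derivative at
$t=0$ of the curvature of $P$ for $g_N+tT$. It is linear in $T$ and smooth in
$P$, and $K'_{g_N}=1$ on complex lines.

Since $N$ is K\"ahler and $b_1(N)>0$, it carries a nonzero holomorphic $1$-form
$\alpha$. For $\theta\in\R$ put $S_\theta=\re(e^{i\theta}\alpha\otimes\alpha)$.
This tensor is traceless, and $\partial_\theta S_\theta=S_{\theta+\pi/2}$. For a
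complex line $L$ and a unit vector $v\in L$, put $\ell(L)=|\alpha(v)|^2$.

\begin{lem}\label{tensors}
\begin{enumerate}
\item For every complex line $L$ and every $v\in L$,
\[\det(S_\theta|_L)=-\ell(L)^2,\qquad d^\nabla S_\theta(v,Jv)=0,\qquad
K'_{S_\theta}(L)=0.\]
\item There is a smooth symmetric tensor $h$ on $N$ such that the mean value
$-\kappa$ of $\tr h$ is negative, and $K'_h(L)\geqslant-\frac14\ell(L)^2$ for
every complex line $L$.
\end{enumerate}
\end{lem}

\begin{proof}
The first identity follows from $\alpha(Jv)=i\alpha(v)$. The second holds
because $\nabla(\alpha\otimes\alpha)$ is complex linear in its three arguments.

The line $L$ is tangent to a totally geodesic complex disk $D$ of curvature
$-1$. For the metric $g_N+tT$, the second fundamental form of $D$ is $O(t)$. By
the Gauss equation, $K'_T(L)$ is then the first variation of the intrinsic
curvature of $D$, that is,
\[2K'_T(L)=\dive\dive(T|_D)-\Delta\tr(T|_D)+\tr(T|_D),\]
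with operators taken on $D$. The restriction of $S_\theta$ to $D$ is the real
part of a holomorphic quadratic differential. It is traceless and
divergence-free, which gives the third identity.

The tensor $T=\re(\alpha\otimes\bar\alpha)$ restricts to $\ell\,g_N$ on $D$,
where $\ell=\ell(TD)$. So $K'_T(L)=\ell-\frac12\Delta\ell$. As $\alpha|_D$ is
holomorphic, $\Delta\log\ell=-2$ where $\ell>0$. Hence
$\Delta\ell\geqslant-2\ell$ there, and also at the zeros of $\ell$, which are
minima. Thus $K'_T(L)\leqslant2\ell$. For $\eta>0$ put
\[h=\tfrac\eta4\,(\eta\,g_N-T).\]
Then $K'_h(L)\geqslant\frac14(\eta^2-2\eta\ell)\geqslant-\frac14\ell^2$. The mean
of $\tr T$ is positive, so that of $\tr h$ is negative for small $\eta$.
\end{proof}

\subsection{A phase function on $Y$}

For a single manifold $Y$, one could take any nonconstant smooth function
$\rho$ and $\beta=|d\rho|^2$ in what follows. The next lemma is needed only to
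make the constants independent of $Y$.

\begin{lem}\label{phase}
There is $c_0=c_0(k,d)>0$ with the following property. For
$0<\delta\leqslant c_0$ and $Y$ as in Proposition \ref{uniform}, there are smooth
functions $\rho$ and $\beta$ on $Y$ such that
\[\beta\geqslant0,\qquad\bigl|\beta-|d\rho|^2\bigr|\leqslant\delta,\qquad
\int_Y\beta\geqslant c_0\Vol(Y),\]
and whose gradients and Hessians are bounded in terms of $k$, $d$ and $\delta$.
\end{lem}

\begin{proof}
We use the usual smoothing in bounded curvature (compare \cite{CG91}). Let
$\psi$ be a $\Lambda$-Lipschitz function on $Y$ and let $0<s\leqslant1/10$. Fix a
smooth function $\chi\geqslant0$, equal to $1$ on $[0,\frac12]$ and to $0$ on
$[1,\infty)$. Let $\psi_s(y)$ be the average of $\psi\circ\exp_y$ with weight
$\chi(|\cdot|/s)$, for the volume of the metric $\exp_y^*g_Y$. Then
\[|\psi_s-\psi|\leqslant\Lambda s,\qquad|d\psi_s|\leqslant C_k\Lambda,\qquad
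|\nabla d\psi_s|\leqslant C_k\Lambda/s.\]
Indeed, near a point $y_0$ we may work in the unit ball of $T_{y_0}Y$ with the
pulled-back metric. There $\psi_s(y)$ is the average of $\psi$ with weight
$\chi(\operatorname{dist}(y,\cdot)/s)$, and the squared distance between points
of the ball of radius $1/4$ is smooth with bounded Hessian, by comparison. It
remains to subtract the constant $\psi(y_0)$ and to differentiate under the
integral sign.

Apply this to the distance from a point $p$, with $s=d/16$, and call the result
$\rho$. Within distance $d/2$ of any point of $Y$ lies a segment of length $d/4$
of a minimizing geodesic issued from $p$. Along this segment $\rho$ varies by at
least $d/8$. So the set $W=\{|d\rho|\geqslant1/2\}$ is $d/2$-dense.

By the Hessian bound, $|d\rho|\geqslant1/4$ within some distance $s_0(k,d)>0$ of
$W$. Take a maximal $2s_0$-separated subset of $W$. The balls of radius $s_0$
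around its points are disjoint, and the closed balls of radius $d/2+2s_0$ cover
$Y$. The Bishop--Gromov inequality gives $\int_Y|d\rho|^2\geqslant2c_0\Vol(Y)$
for some $c_0(k,d)>0$.

Finally, $|d\rho|^2$ is Lipschitz with a constant depending only on $k$ and $d$.
We obtain $\beta$ by smoothing it at a small enough scale.
\end{proof}

\subsection{The oscillating metric}

We prove Proposition \ref{uniform}. By Lemma \ref{tensors} there is a constant
$C_0$, depending only on $N$ and $\alpha$, such that for all $\theta$ and all
planes $P$,
\[|K'_{S_\theta}(P)|\leqslant C_0\,\tau(P),\qquad
\Bigl|\frac{d^2}{dt^2}\Big|_{t=0}K_{g_N+tS_\theta}(P)\Bigr|\leqslant2C_0.\]
Put $a=c_0\kappa/(4m)$. Choose $\lambda$ large and $\delta\in(0,c_0]$ small, so
that
\begin{equation}\label{choice}
\frac{C_0+C_0^2}{\lambda^2}+\frac\delta4\max\ell^2\leqslant\frac a2,
\end{equation}
and let $\rho$ and $\beta$ be given by Lemma \ref{phase}. We define
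$g_\e=\gamma_y\oplus g_Y$, where $\gamma_y$ is the following metric on
$N\times\{y\}$:
\[\gamma_y=g_N+\frac\e\lambda\,S_{\lambda\rho(y)}
+\e^2\bigl(a\,g_N+\beta(y)\,h\bigr).\]

All implicit constants below depend only on $(N,k,d)$. To see this, compute at
a point $(x,y)$ with normal coordinates on $Y$ centered at $y$. The first
derivatives of $g_Y$ vanish at $y$, and its second derivatives enter only the
components of $R$ with four arguments tangent to $Y$. The other components
depend only on the $2$-jet of $\gamma$, which is controlled by Lemma
\ref{phase}. In particular $R-R^\circ=O(\e)$.

Let $P$ be a plane tangent to $N$, put $\tau=\tau(P)$, and let $L$ be a complex
line at distance $O(\tau)$ from $P$. Taylor's formula and Lemma \ref{tensors}
give
\[K^{\mathrm{leaf}}(P)\geqslant-1+\frac34\tau^2-\frac{C_0\e\tau}\lambda
+\e^2\Bigl(a-\frac{C_0}{\lambda^2}-\frac\beta4\,\ell(L)^2\Bigr)
-O(\e^2\tau+\e^3).\]
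By \eqref{koszul}, we have
$B_\nu=-\frac12d\rho(\nu)\,S_{\lambda\rho+\pi/2}$. So \eqref{gauss},
\eqref{codazzi} and Lemma \ref{tensors} give
\[K(P)=K^{\mathrm{leaf}}(P)+\frac{\e^2}4|d\rho|^2\ell(L)^2+O(\e^2\tau+\e^3),
\qquad c(P)=O(\e\tau+\e^2).\]
We now use $C_0\e\tau/\lambda\leqslant\tau^2/4+C_0^2\e^2/\lambda^2$, the
inequality $\beta\leqslant|d\rho|^2+\delta$, and \eqref{choice}. We obtain
\[K(P)-4c(P)^2\geqslant-1+\frac12\tau^2+\frac a2\e^2
-O\bigl(\e(\tau^2+\e^2)\bigr),\]
which is at least $-1$ for small $\e$. Also $K(P)\leqslant-\frac14+O(\e)<0$. Thus
$|K(P)|+4c(P)^2\leqslant1$. Planes tangent to $Y$ have $|K|\leqslant1$ and $c=0$.
Lemma \ref{criterion} gives $|K(g_\e)|\leqslant1$.

For a small symmetric endomorphism $T$ one has $\det(1+T)\leqslant e^{\tr T}$.
As $S_\theta$ is traceless, the volume density of $g_\e$ with respect to the
product metric is at most $\exp\bigl(\frac{\e^2}2(2ma+\beta\tr h)\bigr)$. Taking
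the mean value,
\[\frac{\Vol(g_\e)}{\Vol(g_N)\Vol(g_Y)}
\leqslant1+\frac{\e^2}2(2ma-c_0\kappa)+O(\e^4)
=1-\frac{c_0\kappa}4\,\e^2+O(\e^4).\]
This proves Proposition \ref{uniform} with $\sigma=c_0\kappa/8$, and with it
case (b) of the main theorem.

\begin{proof}[Proof of Theorem \ref{product}]
By the theorem of Gromov and Ruh (\cite{Gro78}, \cite{Ruh82}), there is
$d=d(k)\in(0,1]$ such that a compact $k$-manifold with $|K|\leqslant1$ and
diameter less than $d$ is diffeomorphic to an infranilmanifold. If $Y$ is an
infranilmanifold then $\MinVol(Y)=0$, and product metrics show that
$\MinVol(N\times Y)=0$. Otherwise Proposition \ref{uniform} applies to every
metric on $Y$ with $|K|\leqslant1$, and we take $\Theta=1-\sigma\e_0^2$.
\end{proof}

\section{Applications}\label{applications}

Product metrics show that the minimal volume is submultiplicative. With a
surface of genus at least $2$ as a factor, the inequality is always strict by a
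definite amount, unless both sides vanish.

\begin{cor}\label{surface}
For each $k\geqslant1$ there is $\Theta_k<1$ such that
\[\MinVol(\Sigma\times Y)\leqslant\Theta_k\MinVol(\Sigma)\MinVol(Y)\]
for every compact orientable surface $\Sigma$ of genus at least $2$ and every
compact $k$-manifold $Y$.
\end{cor}

\begin{proof}
Fix a hyperbolic surface $N$ of genus $2$. The surface $\Sigma$ covers $N$ with
degree $q=|\chi(\Sigma)|/2$, and $\MinVol(\Sigma)=q\Vol(N)$ by the Gauss--Bonnet
formula. Lifting metrics gives
$\MinVol(\Sigma\times Y)\leqslant q\MinVol(N\times Y)$. We conclude with Theorem
\ref{product}.
\end{proof}

Grouping the factors in pairs, we see that the best constant in an estimate of
the form \eqref{merlin} tends to $0$ at least exponentially with $n$.

\begin{cor}
If $M$ is a product of $n$ compact orientable surfaces of genus at least $2$,
then
\[\MinVol(M)\leqslant\Theta_2^{\lfloor n/2\rfloor}\Vol(M,g_0).\]
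\end{cor}

We end with the minimal entropy problem. The proof in \cite{Mer16} that $g_0$
minimizes the normalized entropy on quotients of $(\HH)^n$ rests on the claim
that a certain form $\Omega$ is a calibration. (We refer to the arXiv version of
June 2014.) We show that this claim fails for $n=2$.

Give $\mathbb S^1=\R/2\pi\mathbb Z$ and $\mathbb T^2=\mathbb S^1\times\mathbb S^1$
their Lebesgue probability measures, and write $\theta=(\theta^1,\theta^2)$. Let
$e=\pm1$ be the orientation cocycle on triples of points of $\mathbb S^1$. Let
$\varphi$ be a unit vector of $L^2(\mathbb T^2)$ and let $f_1,\dots,f_4$ be
orthogonal to $\varphi$. Put $m_0=\varphi^2d\theta$ and
$m_j=\varphi f_j\,d\theta$. The form is
\[\Omega_\varphi(f_1,\dots,f_4)=\frac1{5!}\sum_{s\in\mathfrak S_5}
\operatorname{sign}(s)\int e(\theta^1_{s(0)},\theta^1_{s(1)},\theta^1_{s(2)})\,
e(\theta^2_{s(2)},\theta^2_{s(3)},\theta^2_{s(4)})\prod_{j=0}^4dm_j(\theta_j).\]
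The claim is that $|\Omega|$, restricted to orthonormal families, is maximal at
$\varphi=1$ on the family
\[(p_1,p_2,p_3,p_4)=\sqrt2\,(\cos\theta^1,\sin\theta^1,\cos\theta^2,\sin\theta^2),\]
where its value is $1/(6\pi^2)$.

\begin{prop}
For $0\leqslant t<1/4$, define $\varphi>0$ by
\[\varphi^2=1+2t\cos(\theta^2-2\theta^1)+2t\cos(\theta^1-2\theta^2),\]
and put $f_j=\varphi p_j$. Then $(\varphi,f_1,\dots,f_4)$ is orthonormal and
\[\Omega_\varphi(f_1,\dots,f_4)=\frac1{6\pi^2}\Bigl(1+\frac{t^4}4\Bigr).\]
\end{prop}

\begin{proof}
The measure $m_0$ has uniform marginals and
$\int e^{i(\theta^1\pm\theta^2)}dm_0=0$. This gives the orthonormality.

Let $q$ and $q'$ be functions of integral zero on $\mathbb S^1$, and let $Q(x)$
be the integral of $q$ over $[0,x]$. For every $x_0$,
\[\omega(q,q'):=\iint e(x_0,x,x')\,q(x)\,q'(x')\,dx\,dx'=2\int Q\,q'.\]
So $\omega$ vanishes on pairs of harmonics of different frequencies, and
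$\omega(\sqrt2\cos lx,\sqrt2\sin lx)=1/(l\pi)$. Let $\omega_i(f_j,f_{j'})$ be the
value of $\omega$ on the densities of the $i$-th marginals of $m_j$ and $m_{j'}$.

Consider a term in the definition of $\Omega$. Either $s(0),s(1)$ are both
nonzero, or $s(3),s(4)$ are both nonzero. Integrating first in these two
variables gives a constant, so the term is, up to sign, a value of $\omega_1$
times a value of $\omega_2$. As $e$ is alternating, the five possible positions
of the index $0$ contribute equally. Hence $\Omega=\frac16\,\omega_1\wedge\omega_2$.

The first marginals of $m_1,\dots,m_4$ have densities
$\sqrt2\,(\cos x,\ \sin x,\ t\cos2x,\ t\sin2x)$, and the second marginals have
densities $\sqrt2\,(t\cos2x,\ t\sin2x,\ \cos x,\ \sin x)$. In the basis $(f^j)$
dual to $(f_j)$, we get
\[\pi\omega_1=f^1\wedge f^2+\tfrac{t^2}2f^3\wedge f^4,\qquad
\pi\omega_2=\tfrac{t^2}2f^1\wedge f^2+f^3\wedge f^4,\]
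and the formula follows.
\end{proof}

The step of \cite{Mer16} which fails is the reduction to $\varphi=1$:
multiplication by $\varphi$ does not preserve orthonormal families. This does
not disprove the entropy inequality for $(\HH)^n$, but its proof requires
another argument.

\end{document}
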